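\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,total={6in,9.1in}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\Sp{\mathbb S^{n-1}}\def\H{\mathcal H}\def\p{\partial}
\def\conv{\operatorname{conv}}\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}

\title[Obstacle backscattering at a single frequency]{Unique determination of polyhedral obstacles by backscattering at a single frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a sound-soft obstacle is determined by its backscattered far field at one fixed wavenumber. In every dimension, we prove that these data determine the convex hull of a polyhedral obstacle and its cone at each vertex of the hull. In particular, they distinguish any two convex polytopes. In the plane they determine a polygonal obstacle completely, convex or not and connected or not, as soon as two of its exterior angles at extreme points have an irrational ratio. We also show that an arbitrary Lipschitz obstacle is determined once a suitable known object with two tips is placed beside it. The wavenumber is arbitrary, and the directions may be confined to any open set.
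\end{abstract}

\section{Introduction}

This paper deals with the recovery of an impenetrable obstacle from monostatic measurements at one frequency. One transducer emits a plane wave, records the echo that returns along the same line, and is then moved to another direction. This is the basic configuration of radar and sonar, and it yields one complex number for each direction.

The problem is formulated as follows. Fix $n\ge2$ and $k>0$. By an \emph{obstacle} we mean the closure $D\subset\R^n$ of a nonempty bounded Lipschitz open set such that $\Omega=\R^n\setminus D$ is connected. For $d\in\Sp$, the total field $u(\cdot,d)=e^{ikx\cdot d}+u^s\in H^1_{loc}(\overline\Omega)$ solves
\begin{equation}\label{eq:direct}
\Delta u+k^2u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\p D,\qquad \lim_{r\to\infty}r^{\frac{n-1}2}(\p_r-ik)u^s=0,
\end{equation}
where $r=|x|$. The far-field pattern is defined by
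\[
u^s(r\hat x,d)=\gamma_ne^{ikr}r^{-\frac{n-1}2}\big(u^\infty(\hat x,d)+O(r^{-1})\big).
\]
The constant $\gamma_n\neq0$ is chosen so that the outgoing fundamental solution with pole $y$ has the pattern $e^{-ik\hat x\cdot y}$. The backscattering data are
\[
b_D(d)=u^\infty(-d,d),\qquad d\in\Sp,
\]
and the inverse problem is to find $D$ from $b_D$. Like the boundary $\p D$, the data depend on $n-1$ variables. They are real analytic in $d$, so their values on a nonempty open set determine them everywhere.

If $u^\infty(\hat x,d)$ is known for all pairs $(\hat x,d)$, uniqueness is a classical theorem of Schiffer \cite[Section 5.1]{CK}. For polyhedral obstacles, one incident direction and all observation directions suffice \cite{AR}. The proofs start from Rellich's lemma, by which the total fields of two candidate obstacles agree near infinity. That step is not available for backscattering, because each incident wave is observed in one direction only.

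Global uniqueness from backscattering is described in \cite{LLS} as a long-standing open problem. The known global results use infinitely many frequencies and rest on high-frequency asymptotics of the kind proved by Majda \cite{Maj}. Christiansen \cite{Chr} treated classes of analytic obstacles. Li, Liu and Shi \cite{LLS} treated smooth strictly convex obstacles, and near-field data are considered in \cite{LL26}. For convex polyhedra there is a high-frequency reconstruction scheme \cite{LL15}, and visible corners of polygons were recently recovered from diffracted pulses in the time domain \cite{BCLX}. At a fixed frequency, Kress and Rundell \cite{KR} obtained a local result near the disc. Haddar, Kusiak and Sylvester \cite{HKS} extracted from the data of a medium a convex set that lies inside the convex hull of its support. We know of no global uniqueness theorem at a fixed frequency for polygons or polyhedra, even convex ones.

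Here we prove such theorems. The problem is solved for convex polytopes in all dimensions, and for all polygons outside an explicit set of measure zero. The method comes from the work of Liu and Tsou \cite{LT} on polygonal inclusions in Calder\'on's problem. They split the solution at a corner into singular and regular parts and test a Green identity against complex geometrical optics (CGO) solutions. The singular part then appears as an exact power of the large parameter. Earlier uses of exponential test functions at corners include Ikehata's enclosure method \cite{Ike}, which employs the complete corner expansion, and the theory of corner scattering \cite{BPS}.

Two further steps adapt this idea to backscattering. First, conservation of energy turns the data into the square of a vector-valued CGO integral. The leading corner coefficient of this square contains a squared norm, which we show is never zero. Second, when the CGO solution has the same modulus at two corners, the square contains products of their singular coefficients. If the singular exponents of the two corners are arithmetically independent, these products can be read off one at a time. They supply infinitely many solutions that are common to the two obstacles, and this replaces Rellich's lemma.

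Section 2 states the main results. Section 3 continues the data to complex directions, and Section 4 contains the analysis at a corner. The main theorems are proved in Section 5. Section 6 extends the argument to obstacles of general shape.

\section{Statement of the main uniqueness results}

A point $v\in\p D$ is called \emph{conical} if $D$ coincides near $v$ with $v+K$ for a closed cone $K$. We call $K$ the cone of $D$ at $v$. In the plane, $K$ is a sector, and its exterior angle $\alpha(v)$ is $2\pi$ minus its opening.

\begin{definition}
An obstacle $D$ belongs to the class $\mathcal D$ if its convex hull $\conv D$ is a polytope and every point of $D\cap\p(\conv D)$ is conical.
\end{definition}

Every polygonal or polyhedral obstacle belongs to $\mathcal D$, whatever its number of components. Inside its convex hull, a member of $\mathcal D$ need only be Lipschitz.

\begin{theorem}\label{thm:hull}
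Let $n\ge2$, $k>0$ and $D,D'\in\mathcal D$. Suppose that $b_D=b_{D'}$ on a nonempty open subset of $\Sp$. Then $\conv D=\conv D'$, and $D$ and $D'$ have the same cone at every vertex of this polytope. In particular, if $D$ and $D'$ are convex polytopes, then $D=D'$.
\end{theorem}

\begin{theorem}\label{thm:plane}
Let $n=2$, $k>0$ and $D\in\mathcal D$. Assume that $\alpha(v)/\alpha(\tilde v)$ is irrational for some pair of vertices $v,\tilde v$ of $\conv D$. If $D'\in\mathcal D$ and $b_D=b_{D'}$ on a nonempty open arc, then $D=D'$.
\end{theorem}

We add three comments on these statements.

\begin{remark}
The stability theorem of \cite{LT} assumes that the solution is nondegenerate at the vertices. No such assumption is needed here; see Lemma \ref{lem:indep}. The proof of Theorem \ref{thm:hull} also gives a formula, \eqref{eq:support} below, for the support function of $D$.
\end{remark}

\begin{remark}
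Theorem \ref{thm:plane} places no condition on the angles of $D'$. Among polygonal obstacles with a given number of vertices, those that violate its hypothesis lie in countably many sets of the form $\alpha_i=q\alpha_j$ with $q\in\Q$. Thus almost every polygonal obstacle is distinguished from all other polygonal obstacles.
\end{remark}

\begin{remark}
Some cases remain open. For a nonconvex polygon whose exterior angles at extreme points are all commensurable, such as a rectilinear one, we obtain only Theorem \ref{thm:hull}. For $n\ge3$, nonconvex obstacles are determined only under the hypotheses of Section 6. We make no claim about smooth obstacles in the absence of a reference object.
\end{remark}

\section{Continuation of the data from real to complex directions}

Let $\nu$ be the unit normal on $\p D$ that points into $\Omega$. A \emph{Dirichlet solution} is a real function $w\in H^1_{loc}(\overline\Omega)$ with $\Delta w+k^2w=0$ in $\Omega$ and $w=0$ on $\p D$. Such a function is analytic in $\Omega$ and continuous on $\overline\Omega$ \cite[Theorem 8.29]{GT}. Its normal derivative belongs to $L^2(\p D)$. This follows from Ne\v cas' estimate \cite[Theorem 4.24]{McL}: on a bounded Lipschitz domain $O$,
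\begin{equation}\label{eq:necas}
\|\p_\nu w\|_{L^2(\p O)}\le C\big(\|w\|_{H^1(O)}+\|\Delta w\|_{L^2(O)}\big),\qquad w\in H^1_0(O).
\end{equation}
The functions $\re u(\cdot,\sigma)$ and $\im u(\cdot,\sigma)$ are Dirichlet solutions. They depend continuously on $\sigma\in\Sp$ in $H^1_{loc}(\overline\Omega)$, so all estimates below are uniform in $\sigma$. We shall use the representation formula and the reciprocity relation \cite[Chapter 3]{CK},
\begin{equation}\label{eq:rep}
u^\infty(\hat x,d)=-\int_{\p D}\p_\nu u(y,d)\,e^{-ik\hat x\cdot y}\,ds(y),\qquad u^\infty(\hat x,d)=u^\infty(-d,-\hat x).
\end{equation}

Let $\H=L^2(\Sp;\R^2)$. Its inner product $\langle\cdot,\cdot\rangle$ is extended \emph{bilinearly} to the complexification. We collect all total fields in the $\H$-valued function
\[
U(x)=\big(\re u(x,\cdot),\ \im u(x,\cdot)\big),
\]
and we define two entire functions of $\zeta\in\C^n$,
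\[
F(\zeta)=\int_{\p D}\p_\nu U(x)\,e^{\zeta\cdot x}\,ds(x),\qquad \beta_D(\zeta)=\langle F(\zeta),F(\zeta)\rangle .
\]
Equivalently,
\begin{equation}\label{eq:beta}
\beta_D(\zeta)=\int_{\Sp}\Big(\int_{\p D}\p_\nu u(x,\sigma)e^{\zeta\cdot x}ds\Big)\Big(\int_{\p D}\p_\nu\overline{u(x,\sigma)}\,e^{\zeta\cdot x}ds\Big)d\sigma .
\end{equation}
It follows that $\beta_{D+a}(\zeta)=e^{2\zeta\cdot a}\beta_D(\zeta)$, so we may move the origin freely.

For orthogonal unit vectors $\omega,\eta$ and $t\in\C\setminus\{0\}$, put
\begin{equation}\label{eq:cgo}
\zeta(t)=\Big(t-\frac{k^2}{4t}\Big)\omega+i\lambda\eta,\qquad \lambda=t+\frac{k^2}{4t}.
\end{equation}
Then $\zeta\cdot\zeta=-k^2$, and $e^{\zeta(t)\cdot x}$ is our CGO solution.

\begin{proposition}\label{prop:data}
For every obstacle $D$ and every $d\in\Sp$,
\begin{equation}\label{eq:optical}
b_D(d)-\overline{b_D(-d)}=2ik|\gamma_n|^2\beta_D(ikd).
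\end{equation}
If $b_D=b_{D'}$ on a nonempty open set, then $\beta_D(\zeta(t))=\beta_{D'}(\zeta(t))$ for all $\omega,\eta,t$.
\end{proposition}

\begin{proof}
Apply Green's formula to $u(\cdot,d)$ and $\overline{u(\cdot,\hat x)}$ in $\Omega\cap B_R$ and let $R\to\infty$. This gives the generalized optical theorem
\[
u^\infty(\hat x,d)-\overline{u^\infty(d,\hat x)}=2ik|\gamma_n|^2\int_{\Sp}u^\infty(\sigma,d)\,\overline{u^\infty(\sigma,\hat x)}\,d\sigma .
\]
Take $\hat x=-d$. By \eqref{eq:rep},
\[
u^\infty(\sigma,d)=-\int_{\p D}\p_\nu u(y,-\sigma)e^{ikd\cdot y}ds,\qquad
\overline{u^\infty(\sigma,-d)}=-\int_{\p D}\p_\nu\overline{u(y,-\sigma)}\,e^{ikd\cdot y}ds .
\]
Comparison with \eqref{eq:beta} proves \eqref{eq:optical}.

If $b_D=b_{D'}$ on an open set, the same holds on $\Sp$ by analyticity. For $t=\frac k2e^{i\phi}$ we have $\zeta(t)=ik(\omega\sin\phi+\eta\cos\phi)$. Hence $\beta_D(\zeta(t))-\beta_{D'}(\zeta(t))$ is holomorphic in $\C\setminus\{0\}$ and vanishes on a circle, so it vanishes identically.
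\end{proof}

From now on $t\to+\infty$. We write
\[
X(t)\sim\sum_{s,p}A_{s,p}\,e^{i\lambda s}\,t^{-p}
\]
if $X(t)-\sum_{p<N}\sum_sA_{s,p}e^{i\lambda s}t^{-p}=O(t^{-N})$ for every $N$. The \emph{frequency} $s$ ranges over a finite set of real numbers. The \emph{power} $p$ ranges over a set of real numbers with finitely many elements below any bound.

Such expansions may be multiplied, and their coefficients are unique. Indeed, suppose $X=0$ and let $p$ be the least power with a nonzero coefficient. Then $\sum_sA_{s,p}e^{i\lambda s}\to0$ as $\lambda\to\infty$. This forces $A_{s,p}=0$ for all $s$, a contradiction.

\section{Decomposition at a corner and the CGO estimates}

Let $v$ be a conical point with cone $K$, and use polar coordinates $x=v+r\hat x$. Since $D$ is Lipschitz, $K$ is, after a rotation, the subgraph of a Lipschitz function homogeneous of degree one. Therefore $\Sigma=\Sp\setminus K$ is a connected Lipschitz domain of the sphere.

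Write the Dirichlet eigenvalues of $\Sigma$ as $\mu_a(\mu_a+n-2)$ with $0<\mu_1<\mu_2\le\cdots$. Choose real orthonormal eigenfunctions $\phi_a$ with $\phi_1>0$. We call the $\mu_a$ the \emph{exponents} of $K$. The function $f_a=r^{\mu_a}\phi_a$ is harmonic outside $K$ and vanishes on $\p K$. The corresponding solution of the Helmholtz equation is $j_a(r)\phi_a$, where
\[
j_a(r)=r^{\mu_a}\sum_{l\ge0}\frac{\Gamma(\mu_a+n/2)}{l!\,\Gamma(\mu_a+n/2+l)}\Big(-\frac{k^2r^2}4\Big)^l .
\]
Fix $r_0\le1/k$ such that $D$ coincides with $v+K$ in $B_{2r_0}(v)$. The series shows that $\frac12\le r^{-\mu_a}j_a(r)\le\frac32$ for $r\le r_0$ and all $a$.

\begin{lemma}\label{lem:decomp}
Every Dirichlet solution has an expansion $w=\sum_aw_aj_a(r)\phi_a$ for $r\le r_0$. For each integer $N\geq1$, the remainder $R_N=w-\sum_{\mu_a<N}w_aj_a\phi_a$ satisfies
\begin{equation}\label{eq:tail}
\int_{\p D\cap\{\rho<r<2\rho\}}|\p_\nu R_N|\,ds\le C\rho^{N+n-2},\qquad 0<\rho\le r_0/4 .
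\end{equation}
If $n=2$, then also $|\p_r^l\p_\nu R_N|\le C_lr^{N-1-l}$ on both sides of the sector for $r\le r_0/2$.
\end{lemma}

\begin{proof}
The function $r\mapsto\int_\Sigma w\phi_a$ solves the same radial equation as $j_a$. Any solution that is not a multiple of $j_a$ behaves like $r^{2-n-\mu_a}$ and has infinite energy. This gives the expansion. By Parseval's identity and the bounds on $j_a$,
\[
\|R_N(v+r\,\cdot)\|_{L^2(\Sigma)}\le3(r/r_0)^N\|w(v+r_0\,\cdot)\|_{L^2(\Sigma)} .
\]
Rescale the shell $\rho/2<r<4\rho$ to unit size. Caccioppoli's inequality and \eqref{eq:necas}, applied to a cut-off of $R_N$, yield \eqref{eq:tail}. When $n=2$, extend $R_N$ oddly across each side and use interior derivative estimates in the rescaled shell.
\end{proof}

Applying the lemma to each component of $U$, we obtain vectors $U_{v,a}\in\H$ with
\[
U=\sum_aU_{v,a}\,j_a(r)\phi_a\quad\text{near }v .
\]
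The next proof uses the dual singular functions of the theory of conical points; see \cite{KMR}.

\begin{lemma}\label{lem:indep}
The vectors $U_{v,a}$, $a\ge1$, are linearly independent. Consequently the Dirichlet solutions
\begin{equation}\label{eq:W}
W_{v,a}(x)=\langle U(x),U_{v,a}\rangle,\qquad a\ge1,
\end{equation}
are linearly independent on every nonempty open subset of $\Omega$.
\end{lemma}

\begin{proof}
Suppose that a finite real combination $\sum t_aU_{v,a}$ vanishes. Then $\sum t_au_a(\sigma)=0$ for all $\sigma$, where $u_a(\sigma)$ denotes the $a$-th coefficient of $u(\cdot,\sigma)$ at $v$.

Let $y_a$ solve the radial equation with $r^{n-1}(j_ay_a'-j_a'y_a)=1$. Let $\chi(r)$ be a cut-off that equals $1$ near $0$ and is supported in $r<r_0$. Put
\[
Z_0=\chi\sum t_ay_a\phi_a,\qquad g=(\Delta+k^2)Z_0\quad\text{in }\Omega .
\]
Then $g\in L^2(\Omega)$, and its support is bounded and avoids $v$. Let $Z_1\in H^1_{loc}(\overline\Omega)$ be the outgoing solution of $(\Delta+k^2)Z_1=-g$ with $Z_1=0$ on $\p D$. Green's formula, followed by an integration by parts in $r$, gives
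\[
Z_1^\infty(-\sigma)=\int_\Omega g(x)u(x,\sigma)\,dx=-\sum t_au_a(\sigma)=0 .
\]
Thus $Z_0+Z_1$ is an outgoing solution of the Helmholtz equation in $\Omega$ with zero far field. By Rellich's lemma and analyticity it vanishes in $\Omega$. Hence $Z_0$ has finite energy near $v$, which is possible only if all $t_a=0$.

Finally, the $m$-th coefficient of $W_{v,a}$ at $v$ is $\langle U_{v,m},U_{v,a}\rangle$, and finite Gram matrices of independent vectors are invertible. So the $W_{v,a}$ are independent on $\Omega$. By analyticity they are independent on each open subset.
\end{proof}

We now test the decomposition against the CGO solution. Suppose that $K\setminus\{0\}\subset\{x\cdot\omega<0\}$, so that $x\cdot\omega\le-c|x|$ on $K$ for some $c>0$. For a real combination $f$ of functions $f_a$ with a common exponent, and a unit vector $\eta\perp\omega$, set
\[
c[f](\eta)=\int_{\p K}\p_\nu f(x)\,e^{(\omega+i\eta)\cdot x}\,ds(x).
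\]
The integral converges absolutely, by homogeneity and \eqref{eq:necas}.

\begin{proposition}\label{prop:asym}
Suppose that $D\subset\{x\cdot\omega\le0\}$ and that $D\cap\omega^\perp$ is a finite set $V$ of conical points. Then
\[
F(\zeta(t))\sim\sum_{v\in V}e^{i\lambda\eta\cdot v}\sum_aC_{v,a}(t)\,U_{v,a}.
\]
Here, with the notation of the cone at $v$,
\[
C_{v,a}(t)=t^{-(\mu_a+n-2)}\Big(c[f_a](\eta)+\sum_{l\ge1}c_{a,l}\,t^{-2l}\Big)
\]
is a formal series that depends on $D$ only through that cone.
\end{proposition}

\begin{proof}
Outside small balls around the points of $V$ we have $x\cdot\omega\le-\delta<0$ on $\p D$. That part of the integral is exponentially small.

Near $v\in V$ we have $|e^{\zeta(t)\cdot x}|\le e^{-ctr/2}$ for $t\geq k$. Summing \eqref{eq:tail} over dyadic values of $\rho$ shows that $R_N$ contributes $O(t^{-(N+n-2)})$.

For a single term of the expansion, $\p_\nu(j_a\phi_a)=r^{-\mu_a}j_a(r)\,\p_\nu f_a$. Substitute $x=v+y/t$, so that
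\[
\zeta(t)\cdot(x-v)=(\omega+i\eta)\cdot y-\frac{k^2}{4t^2}(\omega-i\eta)\cdot y .
\]
The substitution produces the factor $t^{-(\mu_a+n-2)}$. Both $r^{-\mu_a}j_a(r)$ and the exponential of the last term are power series in $t^{-2}$ with constant term $1$. After multiplication by $e^{(\omega+i\eta)\cdot y}$, their Taylor remainders of order $l$ are bounded by $C_lt^{-2l}(1+|y|)^{2l}e^{-c|y|/2}$. Termwise integration gives $C_{v,a}$.
\end{proof}

The following proposition provides the lower bound. We extend each $f_a$ by zero to $K$, so that $\Delta f_a=\p_\nu f_a\,ds$ as a distribution on $\R^n$.

\begin{proposition}\label{prop:lower}
Let $K,K'$ be cones as above, both contained in $\{x\cdot\omega<0\}\cup\{0\}$. Let $f$ and $f'$ be real combinations of their singular functions, all with the same exponent $\mu\notin\Z$.
\begin{enumerate}
\item If $c[f](\eta)=c[f'](\eta)$ for all $\eta$, then $f=f'$ in $\{x\cdot\omega>0\}$.
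\item If $f\ne0$, then $c[f]\ne0$ on an open dense set of unit vectors $\eta\perp\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $x=y+s\omega$ with $y\in\omega^\perp$. Put $h=f-f'$ and $T=\Delta h$. The measure $T$ is homogeneous and is supported in $K\cup K'$. By the hypothesis and homogeneity,
\[
\int e^{|\xi|s+i\xi\cdot y}\,dT=0\qquad\text{for all }\xi\in\omega^\perp\setminus\{0\}.
\]
Take $\psi\in C_c^\infty(0,\infty)$ and $a(y)=\int\hat a(\xi)e^{i\xi\cdot y}d\xi$ with $\hat a\in C_c^\infty(\omega^\perp\setminus\{0\})$. The function
\[
V(y,s)=-\iint\frac{\hat a(\xi)}{2|\xi|}\,e^{i\xi\cdot y-|\xi||s-s'|}\,\psi(s')\,ds'\,d\xi
\]
is a Schwartz function with $\Delta V=a(y)\psi(s)$. For $s\le0$ it is a superposition of the exponentials $e^{|\xi|s+i\xi\cdot y}$. Fubini's theorem gives
\[
\int h\,a\psi\,dx=\int V\,dT=0 .
\]
So for each $s>0$ the Fourier transform of $h(\cdot,s)$ is supported at the origin, and $h(\cdot,s)$ is a polynomial. By homogeneity, $h=\sum_\gamma h_\gamma y^\gamma s^{\mu-|\gamma|}$ is a finite sum for $s>0$.

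Suppose $h_\gamma\ne0$ with $|\gamma|$ maximal. The coefficient of $y^\gamma$ in the equation $\Delta h=0$ gives $(\mu-|\gamma|)(\mu-|\gamma|-1)=0$. This is impossible, since $\mu\notin\Z$.

(2) A nonzero $f$ is analytic in the connected set $\R^n\setminus K$, so it cannot vanish in a half-space. By (1) with $f'=0$, we have $c[f]\not\equiv0$. For $n\ge3$, the function $c[f]$ is real analytic on a connected sphere. For $n=2$, its two values are complex conjugates. The claim follows in both cases.
\end{proof}

In the plane the series $C_{v,a}$ reduces to one term, and the supporting line may contain whole sides of $D$.

\begin{proposition}\label{prop:plane}
Let $n=2$ and $D\in\mathcal D$, and suppose that $\omega^\perp$ is a supporting line with $D\subset\{x\cdot\omega\le0\}$. Let $v_j=s_j\eta$ be the finitely many corners of $D$ on this line, and put $\tau_j=\pi/\alpha(v_j)\in(\frac12,1)$. Then
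\begin{equation}\label{eq:Fplane}
F(\zeta(t))\sim\sum_je^{i\lambda s_j}\sum_{m\ge1}\kappa_{j,m}\,U_{v_j,m}\,t^{-m\tau_j}.
\end{equation}
The constant $\kappa_{j,m}$ depends on $D$ only through the sector at $v_j$. It vanishes if and only if $m\tau_j\in\Z$.
\end{proposition}

\begin{proof}
With $z=x\cdot\omega+i\,x\cdot\eta$ we have $\zeta(t)\cdot x=tz-k^2\bar z/(4t)$. Insert a smooth radial cut-off $\chi$ at each corner $v_j$. What remains of the integral consists of a part supported in $\re z\le-\delta$ and a part supported inside sides of $D$ that lie on the line. On such sides $\p_\nu U$ is smooth, by odd reflection, and the exponential is $e^{i\lambda x\cdot\eta}$. Both parts are $O(t^{-N})$ for every $N$.

Fix a corner and drop the index $j$. In the $z$-plane the exterior sector is $\theta_0<\theta<\theta_1=\theta_0+\alpha$, where $-\frac{3\pi}2<\theta_0\le-\frac\pi2$ and $\frac\pi2\le\theta_1<\frac{3\pi}2$. We have $\mu_m=m\tau$ and
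\[
\phi_m=\sqrt{2/\alpha}\,\sin\mu_m(\theta-\theta_0).
\]
On the two sides, $e^{\zeta\cdot(x-v)}=e^{-pr}$ with $p=q-k^2/(4q)$. Here $q=te^{i(\theta_0+\pi)}$ on the first side and $q=te^{i(\theta_1-\pi)}$ on the second. In both cases $|\arg q|\le\pi/2$, $\re p\ge0$ and $|p|\ge t/2$ for $t\geq k$. By the last assertion of Lemma \ref{lem:decomp}, we may integrate by parts $N-1$ times, so $R_N$ contributes $O(t^{1-N})$.

It remains to treat a single term. Uniformly in $\re p\ge0$,
\[
\int_0^\infty\chi(r)r^{\varrho-1}e^{-pr}dr=\Gamma(\varrho)p^{-\varrho}+O(|p|^{-N})
\]
for all $\varrho>0$ and all $N$; see \cite[Chapter II]{Erd}. Apply this to the power series of $j_m(r)=\Gamma(\mu_m+1)(2/k)^{\mu_m}J_{\mu_m}(kr)$, and treat its remainder by integration by parts. The resulting series in $1/p$ converges for $|p|>k$ to the Laplace transform, which is given by \cite[\S13.2]{Wat}
\[
\int_0^\infty\mu J_\mu(kr)e^{-pr}\frac{dr}r=\Big(\frac k{p+\sqrt{p^2+k^2}}\Big)^\mu=\Big(\frac k{2q}\Big)^\mu .
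\]
Hence
\[
\int_0^\infty\chi(r)\,\mu_mj_m(r)e^{-pr}\frac{dr}r=\Gamma(\mu_m+1)\,q^{-\mu_m}+O(t^{-N}).
\]
The normal derivative of $j_m\phi_m$ equals $\sqrt{2/\alpha}\,\mu_mj_m/r$ on the first side, and $(-1)^{m+1}$ times this on the second. Adding the two sides and using $\mu_m\alpha=m\pi$, we obtain \eqref{eq:Fplane} with
\[
\kappa_m=-2i\sqrt{2/\alpha}\;\Gamma(\mu_m+1)\,e^{-i\mu_m\theta_0}\sin(\pi\mu_m).\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:hull} and \ref{thm:plane}}

Primes refer to the obstacle $D'$. By Proposition \ref{prop:data}, $\beta_D$ and $\beta_{D'}$ agree along every curve \eqref{eq:cgo}.

\begin{proof}[Proof of Theorem \ref{thm:hull}]
Let $\omega$ be a direction for which $x\cdot\omega$ attains its maximum over $\conv D$ at a single vertex $v$. Such directions form an open dense set. The domain $\Sigma$ at $v$ contains a closed hemisphere. An open hemisphere has first exponent $1$, so $0<\mu_1<1$ by domain monotonicity. Proposition \ref{prop:asym} and a translation give
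\begin{equation}\label{eq:lead}
\beta_D(\zeta(t))=e^{2\zeta(t)\cdot v}\,t^{-2(\mu_1+n-2)}\Big(\|U_{v,1}\|^2\,c[f_1](\eta)^2+o(1)\Big).
\end{equation}
We have $U_{v,1}\ne0$ by Lemma \ref{lem:indep}. By Proposition \ref{prop:lower}, $c[f_1](\eta)\ne0$ for an open dense set of $\eta$. For those $\eta$,
\begin{equation}\label{eq:support}
\max_{x\in D}x\cdot\omega=\lim_{t\to\infty}\frac1{2t}\log|\beta_D(\zeta(t))| .
\end{equation}
The same is true of $D'$. The two support functions therefore agree on a dense set, and $\conv D=\conv D'$.

Now fix a vertex $v$ of the common hull and a direction $\omega$ that exposes it. Compare \eqref{eq:lead} for $D$ and $D'$. A generic $\eta$ gives $\mu_1=\mu_1'$. With $f=\|U_{v,1}\|f_1$ and $f'=\|U'_{v,1}\|f_1'$, we then have
\[
(c[f]-c[f'])(c[f]+c[f'])=0\qquad\text{for all }\eta .
\]
One of the two factors vanishes identically. This follows from analyticity if $n\ge3$ and from complex conjugation if $n=2$. By Proposition \ref{prop:lower}, $f=\pm f'$ in a half-space. The sign is $+$ because both functions are positive there.

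Let $\Sigma_0$ be the component of $\Sigma\cap\Sigma'$ that contains the hemisphere $\{x\cdot\omega>0\}\cap\Sp$. Then $f=f'$ on $\overline{\Sigma_0}$. A boundary point of $\Sigma_0$ inside $\Sigma$ would lie on $\p\Sigma'$, and there $f>0=f'$. So there is no such point, and $\Sigma_0=\Sigma$ by connectedness. In the same way $\Sigma_0=\Sigma'$. Thus the two cones coincide.
\end{proof}

For Theorem \ref{thm:plane} we need Schiffer's argument in the following form. Let $G$ be the unbounded component of $\Omega\cap\Omega'$.

\begin{lemma}\label{lem:schiffer}
Let $D,D'$ be obstacles, and let $(w_l)$ and $(w_l')$ be infinite linearly independent sequences of Dirichlet solutions for $D$ and $D'$. If each $w_l$ is a nonzero multiple of $w_l'$ on some nonempty open subset of $G$, then $D=D'$.
\end{lemma}

\begin{proof}
The proportionality extends to $\overline G$ by analyticity and continuity. Since $\p G\subset\p D\cup\p D'$, every $w_l$ vanishes on $\p G$.

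Suppose that the bounded open set $O=\Omega\setminus\overline G$ is nonempty. Each $w_l$ belongs to $H^1(O)\cap C(\overline O)$ and vanishes on $\p O\subset\p D\cup\p G$. Hence $w_l\in H^1_0(O)$. The $w_l$ remain independent on $O$, so $k^2$ is a Dirichlet eigenvalue of $O$ of infinite multiplicity. This is impossible for a bounded open set.

Therefore $\Omega\subset\overline G\subset\overline{\Omega'}$. So the interior of $D'$ lies in $D$, and $D'\subset D$. The reverse inclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
\emph{Step 1: choice of a side.} By Theorem \ref{thm:hull}, $D$ and $D'$ have the same convex hull and the same sectors at its vertices. Commensurability is an equivalence relation, so two \emph{consecutive} vertices of the hull have incommensurable exterior angles. At least one of these two angles is not a rational multiple of $\pi$. Call the corresponding vertex $v_0$ and take it as the origin. Let $\eta$ point from $v_0$ to the other vertex, and let $\omega$ be the outer normal of this side of the hull.

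In the notation of Proposition \ref{prop:plane}, order the corners of $D$ on this side so that $0=s_0<s_1<\cdots$. The number $\tau_0$ is irrational, and hence $\kappa_{0,m}\ne0$ for all $m$. Let $j\geq1$ be the first index with $\tau_j\notin\Q\tau_0$. It exists because the last corner has this property. Define $j'$ in the same way for $D'$.

\emph{Step 2: the data locate $v_j$.} Squaring \eqref{eq:Fplane} gives
\begin{equation}\label{eq:square}
\beta_D(\zeta(t))\sim\sum_{p,q}e^{i\lambda(s_p+s_q)}\sum_{m,l\ge1}\kappa_{p,m}\kappa_{q,l}\,\langle U_{v_p,m},U_{v_q,l}\rangle\,t^{-m\tau_p-l\tau_q}.
\end{equation}
A frequency smaller than $s_j$ involves only indices $p,q<j$, so all its powers lie in $\Q\tau_0$. At the frequency $s_j$, powers outside $\Q\tau_0$ come only from $\{p,q\}=\{0,j\}$. These powers $m\tau_0+l\tau_j$ are pairwise distinct, and their coefficients are
\begin{equation}\label{eq:coef}
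2\kappa_{0,m}\kappa_{j,l}\,\langle U_{v_0,m},U_{v_j,l}\rangle .
\end{equation}
The inner product in \eqref{eq:coef} is the $m$-th coefficient at $v_0$ of the solution $W_{v_j,l}$ from \eqref{eq:W}. That solution does not vanish identically near $v_0$, by Lemma \ref{lem:indep}. Also $\kappa_{j,1}\ne0$, because $\frac12<\tau_j<1$. Hence \eqref{eq:coef} is nonzero for $l=1$ and some $m$.

It follows that $s_j$ is the least frequency in \eqref{eq:square} at which a power outside $\Q\tau_0$ has a nonzero coefficient. The same description applies to $D'$, so $s_j=s'_{j'}$.

\emph{Step 3: the data determine $\tau_j$.} Write $\tau=\tau_j$ and $\tau'=\tau'_{j'}$. By Step 2, some power $m\tau_0+\tau$ occurs for $D$ at the frequency $s_j$. It must also occur for $D'$, and the same holds with the roles exchanged. Thus there are integers $l,l'\ge1$ with
\[
\tau-l'\tau'\in\Z\tau_0,\qquad\tau'-l\tau\in\Z\tau_0 .
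\]
Then $(1-ll')\tau\in\Z\tau_0$, which forces $l=l'=1$. So $\tau-\tau'\in\Z\tau_0$. Since $|\tau-\tau'|<\frac12<\tau_0$, we conclude that $\tau=\tau'$.

\emph{Step 4: conclusion.} The coefficients \eqref{eq:coef} for $D$ and $D'$ now agree for every pair $(m,l)$. The two obstacles have the same sector at $v_0$. They therefore have the same functions $j_m\phi_m$ there and the same nonzero constants $\kappa_{0,m}$. By Lemma \ref{lem:decomp},
\[
\kappa_{j,l}\,W_{v_j,l}=\kappa'_{j',l}\,W'_{v'_{j'},l}\quad\text{near }v_0,\qquad l\ge1 .
\]
Both constants are nonzero whenever $l\tau\notin\Z$, which happens for infinitely many $l$. The points near $v_0$ with $x\cdot\omega>0$ belong to $G$. Lemmas \ref{lem:indep} and \ref{lem:schiffer} now give $D=D'$.
\end{proof}

\section{On obstacles of general shape}

The last proof used only the part of $D$ near one supporting line. We now carry this over to all dimensions, with no assumption on the rest of the obstacle. The condition on the angles becomes a condition on the exponents.

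\begin{definition}\label{def:nonres}
Let $K$ and $\tilde K$ be cones with exponents $(\mu_a)$ and $(\tilde\mu_l)$. The pair $(K,\tilde K)$ is \emph{nonresonant} if no $\mu_a$ is an integer and there are infinitely many $l$ such that
\begin{equation}\label{eq:nonres}
\tilde\mu_l\notin\Z\qquad\text{and}\qquad\tilde\mu_l-\tilde\mu_{l'}+\mu_a-\mu_{a'}\notin\Z\quad\text{for all }l'\ne l\text{ and all }a,a'.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:tips}
Let $D,D'\subset\{x\cdot\omega\le0\}$ be obstacles in $\R^n$ that meet $\omega^\perp$ in exactly the same two points $v\neq\tilde v$. Suppose that both have the cone $K$ at $v$ and the cone $\tilde K$ at $\tilde v$, and that $(K,\tilde K)$ is nonresonant. If $b_D=b_{D'}$ on a nonempty open set, then $D=D'$.
\end{theorem}

\begin{proof}
Use the same eigenfunctions for both obstacles, and consider the real numbers
\[
M_{al}=\langle U_{v,a},U_{\tilde v,l}\rangle-\langle U'_{v,a},U'_{\tilde v,l}\rangle .
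\]
Let $\eta\cdot(v-\tilde v)\ne0$. Square the expansion of Proposition \ref{prop:asym}. The three frequencies $2\eta\cdot v$, $\eta\cdot(v+\tilde v)$ and $2\eta\cdot\tilde v$ are distinct. By Proposition \ref{prop:data}, the middle one gives the identity of formal series
\[
\sum_{a,l}M_{al}\,C_{v,a}(t)\,C_{\tilde v,l}(t)=0 .
\]
The powers in $C_{v,a}C_{\tilde v,l}$ lie in $\mu_a+\tilde\mu_l+\Z$. Fix an index $l$ that satisfies \eqref{eq:nonres}. Its terms share no power with the terms of any other index $l'$, so
\[
C_{\tilde v,l}(t)\sum_aM_{al}\,C_{v,a}(t)=0 .
\]
Suppose that $M_{al}\ne0$ for some $a$. Let $\mu$ be the least exponent $\mu_a$ for which this happens, and put $f=\sum_{\mu_a=\mu}M_{al}f_a\ne0$. The leading coefficient of the last identity gives $c[\tilde f_l](\eta)\,c[f](\eta)=0$. This holds on an open dense set of $\eta$, which contradicts Proposition \ref{prop:lower}(2).

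Hence $M_{al}=0$ for all $a$, that is, $W_{\tilde v,l}=W'_{\tilde v,l}$ near $v$. This is true for infinitely many $l$, and Lemmas \ref{lem:indep} and \ref{lem:schiffer} finish the proof.
\end{proof}

It remains to exhibit nonresonant pairs. We use an analytic deformation, as is customary in proofs of generic spectral simplicity; see \cite{HJ}. Let $n\ge3$. Let $g$ be a Lipschitz function on $\R^{n-1}$ that is homogeneous of degree one and positive away from $0$. Put
\[
K_s=\{(x',x_n):x_n\le-s\,g(x')\},\qquad s>0 .
\]
Assume that $P=\{g<1\}$ has infinitely many simple Dirichlet eigenvalues. One example is a centred box whose side lengths have inverse squares that are linearly independent over $\Q$. The cones $K_s$ are then pyramids.

\begin{proposition}\label{prop:generic}
For all but countably many $s$, the cone $K_s$ has no integer exponent. If $K$ is any cone without integer exponents, then $(K,K_s)$ is nonresonant for all but countably many $s$.
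\end{proposition}

\begin{proof}
Write $s=-\cot\varepsilon$ with $\pi/2<\varepsilon<\pi$, and write points of $\Sp$ as $(\vartheta\sin\theta,\cos\theta)$ with $\vartheta\in\mathbb S^{n-2}$. Then
\[
\Sp\setminus K_s=\{\theta<\theta_\varepsilon(\vartheta)\},\qquad\theta_\varepsilon=\arg\big(g(\vartheta)\cos\varepsilon+i\sin\varepsilon\big).
\]
The right-hand side defines a domain $\Sigma_\varepsilon$ for every $\varepsilon\in(0,\pi)$. The function $\Theta_\varepsilon=\theta_\varepsilon/\varepsilon$ is positive and Lipschitz in $\vartheta$. It depends analytically on $\varepsilon\in(-\pi,\pi)$, and $\Theta_0=1/g$.

Pull $\Sigma_\varepsilon$ back to the unit ball of $\R^{n-1}$ by $\theta=\rho\,\theta_\varepsilon(\vartheta)$, and divide the metric by $\varepsilon^2$. The result is
\[
d(\rho\Theta_\varepsilon)^2+\varepsilon^{-2}\sin^2(\varepsilon\rho\Theta_\varepsilon)\,d\vartheta^2 .
\]
This metric has bounded measurable coefficients, is uniformly elliptic, and is analytic in $\varepsilon\in(-\pi,\pi)$. At $\varepsilon=0$ it is isometric to the Euclidean domain $P$.

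By the Rellich--Kato theory of analytic families of forms \cite[Chapter VII]{Kato}, its Dirichlet eigenvalues can be listed, with multiplicity, as analytic functions $\Lambda_l(\varepsilon)$. The branches extend over the whole interval, since $|\Lambda_l'|\le C\Lambda_l$ on compact subintervals. The exponents of $\Sigma_\varepsilon$, labelled in the same way, satisfy $\tilde\mu_l(\tilde\mu_l+n-2)=\varepsilon^{-2}\Lambda_l$. So they are analytic on $(0,\pi)$, and
\[
\varepsilon\tilde\mu_l(\varepsilon)\to\sqrt{\Lambda_l(0)}>0\qquad\text{as }\varepsilon\to0 .
\]
Therefore no $\tilde\mu_l$ is constant. If $\Lambda_l(0)$ is a simple eigenvalue of $P$, then no difference $\tilde\mu_l-\tilde\mu_{l'}$ with $l'\ne l$ is constant either.

A nonconstant analytic function takes values in a given countable set at only countably many points. Apply this to the functions $\tilde\mu_l$ with the set $\Z$, and to the differences with the set $\{\mu_{a'}-\mu_a+m:a,a'\ge1,\ m\in\Z\}$. Both assertions follow.
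\end{proof}

In the plane, the exponents are $m\pi/\alpha$ and $l\pi/\tilde\alpha$. Two sectors are thus nonresonant whenever $1$, $\pi/\alpha$ and $\pi/\tilde\alpha$ are linearly independent over $\Q$.

Our last result is an analogue, for backscattering, of the reference ball technique for phaseless data \cite{ZG}.

\begin{corollary}
In every dimension $n\ge2$ there is a union $E\subset\{x_n\le0\}$ of two disjoint convex polytopes with the following property. Let $k>0$, and let $T,T'\subset\{x_n<0\}\setminus E$ be compact sets such that $E\cup T$ and $E\cup T'$ are obstacles. If $b_{E\cup T}=b_{E\cup T'}$ on a nonempty open set, then $T=T'$.
\end{corollary}

\begin{proof}
Choose a nonresonant pair of pyramids by Proposition \ref{prop:generic}, or a nonresonant pair of sectors if $n=2$. Place their tips at two distinct points of $\{x_n=0\}$, with the rest of each cone below this hyperplane. Cut them off close enough to the tips that they are disjoint. Theorem \ref{thm:tips} applies with $\omega=(0,\dots,0,1)$.
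\end{proof}

\end{document}
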